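\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}

\begin{document}

\title{The Morse index theorem for the widths of an arbitrary\\ Riemannian three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Morse index theorem for the volume spectrum of a closed three-manifold, with no assumption on the smooth metric. For every $p$, the $p$-width is exactly the area of a cycle of disjoint embedded minimal surfaces whose index is at most $p$ and whose index plus nullity is at least $p$, both counted with multiplicity. The lower bound was known for bumpy metrics and under positive Ricci curvature, where multiplicity does not occur.

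The proof adds to the area a small nonlocal self-attraction built from the heat kernel. Like the fractional perimeter, the corrected functional prevents sheets from merging and necks from pinching. Its critical points, however, are classical minimal surfaces of a nearby metric, and the correction can be removed without losing index.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The ``generic'' Morse index theorem}

The widths $\omega_1\le\omega_2\le\dots$ of a closed Riemannian manifold are a nonlinear counterpart of the Laplace spectrum. The number $\omega_p$ is a min-max value of the area over $p$-dimensional families of cycles. Morse theory therefore predicts that it is attained by a minimal hypersurface with
\[
\text{index}\ \le\ p\ \le\ \text{index}+\text{nullity}.
\]
Marques and Neves conjectured this for generic metrics, and it is now a theorem.

\begin{theorem}[\cite{CM,MN2,Zhou}]\label{generic}
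Let $(M^3,g)$ be closed, with $g$ bumpy or of positive Ricci curvature. For every $p\ge1$ there is a two-sided embedded minimal surface $\Sigma_p$, possibly disconnected, of area $\omega_p$ and with $\ind(\Sigma_p)\le p\le\ind(\Sigma_p)+\nul(\Sigma_p)$.
\end{theorem}

The same holds up to dimension seven \cite{MN2,Zhou}; see also \cite{LLWWWW}. For an arbitrary metric the upper bound on the index survives \cite{MN1,Gas}. The proofs of the lower bound do not, because they need multiplicity one, and Wang and Zhou \cite{WZ} have shown that this can fail. Song's proof of Yau's conjecture for all metrics \cite{Song} and the noncompactness theorems in \cite{Aiex,SS} argue indirectly and do not bound the index at the widths from below.

The obstruction is geometric. Approximate $g$ by bumpy metrics. The surfaces of Theorem \ref{generic} may then converge with multiplicity to a degenerate stable surface $S$, their sheets being joined by necks that pinch. Each neck carries index, and the limit retains no trace of it. Near $S$ the approximating metrics can have surfaces of index one, and generically these have doublings with arbitrarily many necks \cite{CS}. It is thus conceivable that a width $\omega_p$ with $p$ very large is explained only by $2S$.

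\subsection{Purpose of the paper}

Caselli, Florit-Simon and Serra \cite{CFS} showed that this obstruction is absent for the fractional perimeter. Nonlocal minimal surfaces of bounded index converge without multiplicity, and their min-max theory works equally well for every metric. They proposed to use these surfaces to study classical ones. The loss of information on the index for degenerate metrics is given in \cite{CDSV} as one motivation for doing so.

We recover this information in dimension three. We keep one feature of the nonlocal theory, the attraction between nearby sheets, and add it to the area as a lower order term.

\subsection{Minimal surfaces, widths and the nonlocal correction}

Throughout, $(M,g)$ is a closed connected smooth Riemannian three-manifold. A \emph{surface} is closed, connected, smooth and embedded unless we say otherwise, and $|S|$ is its area. We put $\widehat S=S$ if $S$ is two-sided, and let $\widehat S$ be the two-sided double cover otherwise.

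For $S$ minimal, $\ind(\widehat S)$ and $\nul(\widehat S)$ refer to the Jacobi operator $L=-\Delta-|A|^2-\mathrm{Ric}(\nu,\nu)$ on $\widehat S$. Its lowest eigenvalue is denoted by $\lambda(S)$.

\begin{definition}
A minimal surface $S$ is \emph{neutral} if $\lambda(S)=0$. A \emph{minimal cycle} is a finite sum of pairwise disjoint minimal surfaces with positive integer multiplicities.
\end{definition}

A neutral surface has $\ind(\widehat S)=0$ and $\nul(\widehat S)=1$. The widths $\omega_p$ are defined with cycles modulo two, as in \cite{LMN}, and satisfy $\omega_p\le Cp^{1/3}$.

Let $P_t$ be the heat semigroup of $g$. For small $b>0$, the \emph{attraction} of a measure $\mu$ on $M$ is
\begin{equation}\label{attr}
A_b(\mu):=-\frac{\kappa}{2}\int_M K_b\mu\,d\mu,\qquad K_b:=\int_{b^{12}}^{b^{10}}P_t\,dt,\qquad \kappa:=b^7 .
\end{equation}
Formally, we work with the functional $|\Sigma|+A_b(\mu_\Sigma)$, where $\mu_\Sigma$ is the area measure of $\Sigma$.

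\subsection{Main results}

\begin{theorem}[\textbf{Morse index theorem for every metric}]\label{main}
Let $(M,g)$ be a closed Riemannian three-manifold and let $p\ge1$. There are pairwise disjoint minimal surfaces $S_1,\dots,S_n$ and positive integers $k_1,\dots,k_n$ such that
\begin{equation}\label{maineq}
\omega_p=\sum_i k_i|\widehat S_i|
\qquad\text{and}\qquad
\sum_i k_i\ind(\widehat S_i)\ \le\ p\ \le\ \sum_i k_i\big(\ind(\widehat S_i)+\nul(\widehat S_i)\big).
\end{equation}
Moreover, every $S_i$ that is not neutral is two-sided and has $k_i=1$.
\end{theorem}

The new assertion is the last inequality in \eqref{maineq}. It says that each sheet over a neutral surface accounts for at most one parameter, and that pinched necks account for none. The other assertions follow from \cite{CM,Dey,Gas}.

\begin{remark}
The weights cannot be omitted. In the examples of \cite{WZ}, $\omega_2$ is attained only by twice a neutral sphere, and the last inequality in \eqref{maineq} is an equality.
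\end{remark}

Discarding the neutral components gives a classical counterpart of the main theorem of \cite{CFS}.

\begin{corollary}\label{cor}
There is $C=C(M,g)$ such that, for all large $p$, there is a two-sided embedded minimal surface $\Sigma_p$, possibly disconnected, with $|\Sigma_p|\le\omega_p$ and
\[
\ind(\Sigma_p)\le p,\qquad \ind(\Sigma_p)+\nul(\Sigma_p)\ge p-Cp^{1/3},\qquad b_1(\Sigma_p;\mathbb Z_2)\ge p/C .
\]
\end{corollary}

In particular, Yau's conjecture for three-manifolds \cite{Song} follows without cutting the manifold along stable surfaces. Combined with Caniato's inequality $b_1\le C(\ind+\text{area})$ \cite{Can}, the corollary shows that both $\ind(\Sigma_p)$ and $b_1(\Sigma_p;\mathbb Z_2)$ are comparable to $p$.

\subsection{Other highlighted results and overview of the paper}

\subsubsection{The corrected functional}
Section \ref{setting} implements the correction for the Allen--Cahn energy. A critical point solves the ordinary Allen--Cahn equation for a conformal metric $e^\ph g$, where $\ph$ is the potential generated by the solution itself. Each sheet lies at the bottom of its own potential well, which raises its Jacobi eigenvalues by about $b$. Corrections of the area by a function of the enclosed volume appear in \cite{MZ}.

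\subsubsection{Estimates near a neutral surface}
Section \ref{estimates} shows that a connected minimal surface with several sheets near a neutral surface is extremely thin. The key is the following height bound, of a kind that goes back to Almgren. The logarithm is the one in the catenoid estimate \cite{KMN}, and it is the reason why our proof is restricted to dimension three.

\begin{proposition}[\textbf{Cost of a neck}]\label{neck}
Given $a,l>0$ there are $c,w_0>0$ with the following property. Let $\Sigma$ be a closed connected immersed surface in $M$ with area at most $a$ and mean curvature $|H|\le1$. If $f:\Sigma\to\mathbb R$ is $l$-Lipschitz and has oscillation $w\in(0,w_0]$, then
\[
\int_\Sigma|\nabla f|^2\ge \frac{c\,w^2}{\log(1/w)} .
\]
\end{proposition}

\subsubsection{Existence and convergence}
An attraction of strength $b$ destroys the doublings of a surface $S$ with $-b^2\le\lambda(S)<0$. It hardly affects those for which $-\lambda(S)$ is of a fixed size. The difficulty lies in between. In Section \ref{existence} we let $b$ depend on the configuration, in such a way that the intermediate range is empty. A free constant in the correction keeps the min-max value unchanged, and this is what gives equality in \eqref{maineq}.

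\section{The Allen--Cahn setting with a nonlocal correction}\label{setting}

Fix $p$, and put $\Lambda:=\omega_p+2$ and $\alpha:=1/24$. Constants $C,c$ depend only on $(M,g)$ and $p$ unless we say otherwise. We write $g_\ph:=e^\ph g$. With $H=\operatorname{div}\nu$ computed in $g$, a surface is $g_\ph$-minimal if and only if $H+\partial_\nu\ph=0$. Let $a_0=a_0(M,g)>0$ be a lower bound for the area of surfaces with $|H|\le1$.

\subsection{Known results}

Let $W(u)=\frac14(1-u^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$, and set
\[
E_\ep(u;g):=\frac1\sigma\int_M\Big(\frac\ep2|\nabla u|^2+\frac{W(u)}\ep\Big)dV_g .
\]
For an even functional $G$ on an open symmetric subset of $H^1(M)\setminus\{0\}$, let $c_p(G)$ be the infimum of the levels $c$ such that $\xi^p\ne0$ in $H^p(\{G<c\}/\pm\,;\mathbb Z_2)$. Here $\xi$ is the class of the double cover. The numbers $c_p(E_\ep)$ are the widths of Gaspar and Guaraco \cite{GG}, and Dey \cite{Dey} proved that
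\begin{equation}\label{dey}
c_p(E_\ep(\,\cdot\,;g))\to\omega_p\qquad\text{as }\ep\to0 .
\end{equation}

\begin{theorem}[\cite{HT,TW,Gua,Gas,CM,Man}]\label{AC}
Let $g_i\to g'$ smoothly and $\ep_i\to0$. Let $u_i$ be critical points of $E_{\ep_i}(\,\cdot\,;g_i)$ with bounded energy and index at most $I$. The following hold along a subsequence.
\begin{itemize}
\item[(a)] The measures $\sigma^{-1}\ep_i|\nabla u_i|^2dV_{g_i}$ and $2(\sigma\ep_i)^{-1}W(u_i)\,dV_{g_i}$ converge to the area measure of a $g'$-minimal cycle $V$, whose components have index at most $I$.
\item[(b)] A component of $V$ that is one-sided, or has multiplicity at least two, is neutral for $g'$.
\item[(c)] Suppose that $V=\Sigma$ is two-sided with multiplicity one. Then $\{u_i=0\}\to\Sigma$ in $C^2$. If $d_i$ is the signed distance to $\{u_i=0\}$, then
\[
u_i=\tanh\big(d_i/(\sqrt2\,\ep_i)\big)+O(\ep_i^2)\quad\text{uniformly on }M .
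\]
For every $k$, the $k$-th eigenvalue of $-\Delta_{g_i}+\ep_i^{-2}W''(u_i)$ converges to the $k$-th Jacobi eigenvalue $\lambda_k(\Sigma;g')$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (a) is due to \cite{HT,TW,Gua,Gas}, part (b) is \cite[Theorem 4.1]{CM}, and part (c) is proved in \cite[Section 5]{CM} and \cite{Man}. These references state their results for a fixed metric. Their estimates depend on the metric only through bounds on its injectivity radius and on finitely many derivatives of its curvature, so the proofs apply unchanged to a smoothly convergent sequence. We use them in this form.
\end{remark}

\begin{lemma}[\cite{Sharp,CKM}]\label{compact}
Let $\ph_j$ be smooth with $\|\ph_j\|_{C^{2,\alpha}}\to0$. Let $\Sigma_j$ be $g_{\ph_j}$-minimal surfaces with $|\Sigma_j|$ and $\ind(\widehat\Sigma_j)$ bounded. A subsequence converges to a minimal surface $S$ of $g$ in Hausdorff distance, as varifolds with an integer multiplicity, and as a multigraph outside a finite set. Moreover:
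\begin{itemize}
\item[(a)] If the multiplicity is one, or if $\lambda(\Sigma_j)$ is bounded below, then $\widehat\Sigma_j$ is eventually a graph over $\widehat S$ that tends to zero in $C^{2,\alpha}$.
\item[(b)] If the multiplicity is at least two, then $\lambda(S)\ge0$.
\end{itemize}
\end{lemma}

The usual proof needs no more than $C^{2,\alpha}$ convergence of the metrics. The curvature estimate away from the points of index concentration follows by blow-up and Schauder estimates. In (b), the normalized difference of the extreme sheets converges to a positive Jacobi field outside a finite set, and such a set has zero capacity.

\subsection{Functionals of the energy measure}

For $\ph\in C^0(M)$ put $\E(u,\ph):=E_\ep(u;g_\ph)$. Its derivative in $\ph$ is the positive measure
\[
\mu_{u,\ph}:=\frac1\sigma\Big(\frac\ep4e^{\ph/2}|\nabla u|^2+\frac{3}{2\ep}e^{3\ph/2}W(u)\Big)dV_g .
\]
In the situation of Theorem \ref{AC}(a), with $g_i=g_{\ph_i}$, the measures $\mu_{u_i,\ph_i}$ converge to the area measure of $V$.

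Let $\mathcal O:=\{u\in H^1(M):E_\ep(u;g)<2\Lambda\}$. We take $\ep$ so small that $0\notin\mathcal O$ and $c_p(E_\ep)<\omega_p+1$. Let $\mathcal M$ be the set of positive measures of mass at most $4\Lambda$. Then $\mu_{u,\ph}\in\mathcal M$ when $u\in\mathcal O$ and $|\ph|\le1/10$.

Let $\Psi(\mu)$ be a smooth function of finitely many quantities $\int\psi\,d\mu$ and $\iint k\,d\mu\,d\mu$, with $\psi$ and $k$ smooth. Its derivative $D\Psi(\mu)$ is a smooth function on $M$. The map $D\Psi$ is continuous from $\mathcal M$, with the weak topology, to $C^\infty(M)$. We call $\Psi$ \emph{admissible} if
\[
|\Psi|+\|D\Psi\|_{C^0}+\|D^2\Psi\|\le\eta_0\quad\text{on }\mathcal M .
\]
Here the last norm is that of operators from measures to $C^0(M)$, and $\eta_0=\eta_0(\Lambda)$ is small. By the contraction principle, for each $u\in\mathcal O$ the equation
\[
\ph=D\Psi(\mu_{u,\ph})
\]
has a unique solution with $|\ph|\le1/10$, and it depends smoothly on $u$. With this $\ph$ and $\mu=\mu_{u,\ph}$, define the even functional
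\begin{equation}\label{defG}
G_\Psi(u):=\E(u,\ph)-\int\ph\,d\mu+\Psi(\mu).
\end{equation}

\begin{lemma}\label{G}
Let $\Psi$ be admissible.
\begin{itemize}
\item[(a)] We have $G_\Psi'(u)=\E_u(u,\ph)$. Hence a critical point of $G_\Psi$ is a critical point of $E_\ep(\,\cdot\,;g_\ph)$.
\item[(b)] We have $\inf_{\mathcal M}\Psi\le G_\Psi-E_\ep\le\sup_{\mathcal M}\Psi$. Also $|G_\Psi-G_{\Psi'}|\le\sup_{\mathcal M}|\Psi-\Psi'|$ for admissible $\Psi'$.
\item[(c)] If $\dot\ph$ and $\dot\mu$ are the derivatives of $\ph$ and $\mu$ in the direction $v$, then
\begin{equation}\label{hess}
G_\Psi''(v,v)=\E_{uu}(v,v)+\E_{u\ph}(v,\dot\ph)=\E_{uu}(v,v)+D^2\Psi(\dot\mu,\dot\mu)-\E_{\ph\ph}(\dot\ph,\dot\ph).
\end{equation}
\item[(d)] $G_\Psi$ has a critical point at level $c_p(G_\Psi)$ with $\ind\le p\le\ind+\nul$.
\end{itemize}
\end{lemma}

\begin{proof}
When we differentiate \eqref{defG}, the terms containing derivatives of $\ph$ or $\mu$ cancel, because $\E_\ph=\mu$ and $D\Psi(\mu)=\ph$. This gives (a). It also shows that $\frac{d}{ds}G_{\Psi_s}=(\partial_s\Psi_s)(\mu)$ along any segment of admissible functions, which gives (b). For (c), differentiate (a) and use
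\[
\dot\mu=\E_{u\ph}(v,\cdot)+\E_{\ph\ph}(\dot\ph,\cdot),\qquad\dot\ph=D^2\Psi\,\dot\mu .
\]

By (b), $c_p(G_\Psi)<\Lambda$ and $\{G_\Psi\le\Lambda\}$ is closed in $H^1(M)$. Along a Palais--Smale sequence the functions $\ph$ subconverge smoothly, so the Palais--Smale condition for $G_\Psi$ follows from that for $E_\ep$. The Hessian is a compact perturbation of $\E_{uu}$, hence Fredholm. Now (d) is the index estimate for cohomological min-max classes \cite{LS}, \cite[Chapter 10]{Gho}. Indeed, after a $C^2$-small equivariant perturbation the critical points are nondegenerate, and $\xi^p$ can become nonzero only when a $p$-cell is attached. One then lets the perturbation tend to zero.
\end{proof}

Since $\E_{\ph\ph}\ge0$, formula \eqref{hess} has the following consequence:
\begin{equation}\label{frozen}
\text{if $D^2\Psi(\mu)\le0$ on a subspace of codimension $k$, then }\ \ind\E_{uu}\le\ind G_\Psi''+k .
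\end{equation}

\subsection{Properties of the attraction}

Put $\delta:=b^6$. The operator $K_b$ is positive semidefinite and its kernel is bounded by $C/\delta$. Since $\kappa/\delta=b$ and $DA_b(\mu)=-\kappa K_b\mu$, we have on $\mathcal M$
\begin{equation}\label{crude}
D^2A_b\le0,\qquad |A_b|+\|DA_b\|_{C^0}+\|D^2A_b\|\le Cb,\qquad\|DA_b\|_{C^0}^2\le Cb\,|A_b| .
\end{equation}
The last bound is the Cauchy--Schwarz inequality. In particular $A_b$ is admissible for small $b$.

Suppose that $\mu(B_r(x))\le\Theta r^2$ for all $x$ and all $r\ge\delta$. The Gaussian bounds for the heat kernel give
\begin{equation}\label{heat}
|\nabla^kP_t\mu|\le C_k\Theta\,t^{-(1+k)/2}\qquad\text{for }\delta^2/2\le t\le1 .
\end{equation}
Integrating in $t$, we find that $f=DA_b(\mu)$ satisfies
\begin{equation}\label{fbounds}
|f|\le C\Theta b^{12},\qquad|\nabla f|\le C\Theta b^7|\log b|,\qquad|\nabla^2f|\le C\Theta b,\qquad|\nabla^3f|\le C\Theta b^{-5}.
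\end{equation}

\begin{lemma}[\textbf{Area ratios}]\label{ratios}
Fix $N$. Let $\mu$ be the area measure of a $g_\ph$-minimal cycle, with $\mu(M)\le\Lambda$ and $|\ph|\le1/10$. Suppose that
\[
\ph=\sum_{i=0}^N\beta_i\,DA_{b_i}(\mu)+\widetilde\ph,\qquad\beta_i\in[0,1],\qquad|\nabla\widetilde\ph|\le1 .
\]
If all $b_i$ are small enough, depending on $N$, then $\mu(B_r(x))\le Cr^2$ for all $x$ and $r$.
\end{lemma}

\begin{proof}
Let $\Theta<\infty$ be the supremum of $\mu(B_r(x))/r^2$, and let $\Theta_i$ be the supremum over $r\ge b_i^6$. Then $\Theta_i\le\min\{\Theta,\Lambda b_i^{-12}\}$. The cycle has $|H|\le\|\nabla\ph\|_\infty$, so the monotonicity formula applies up to scale $c/(1+\|\nabla\ph\|_\infty)$. Together with \eqref{fbounds}, this gives
\[
\Theta\le C(1+\|\nabla\ph\|_\infty^2)\le C+C_N\sum_i\Theta_i^2\,b_i^{14}|\log b_i|^2\le C+C_N\,\Theta\sum_ib_i^2|\log b_i|^2 .
\]
The last term can be absorbed.
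\end{proof}

\begin{definition}
A smooth function $\ph$ is \emph{$b$-small} if $\|\ph\|_{C^{1,\alpha}}\le b^{13/2}$ and $\|\ph\|_{C^{2,\alpha}}\le b^{1/2}$.
\end{definition}

Suppose that $f$ satisfies $|f|\le Cb^7$ and the three derivative bounds in \eqref{fbounds} with $\Theta\le C$. By interpolation,
\begin{equation}\label{interp}
\|f\|_{C^{1,\alpha}}\le Cb^{27/4}|\log b|,\qquad\|f\|_{C^{2,\alpha}}\le Cb^{3/4}.
\end{equation}
Hence, for small $b$, a sum of boundedly many such functions with parameters at most $b$ is $b$-small.

\section{Estimates for minimal surfaces close to a neutral one}\label{estimates}

\subsection{Foliations}

Let $S$ be a minimal surface with $\lambda(S)\ge0$. The normal exponential map identifies a neighborhood of $S$, or its double cover, with $\widehat S\times(-z_0,z_0)$. A \emph{lift} of a surface $\Sigma$ close to $S$ is a connected component of its preimage. A lift that is a graph over $\widehat S$ is a copy of $\widehat\Sigma$. For $\ph=0$ the following construction is standard \cite{BBN,Song}. Its constants depend on $S$.

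\begin{lemma}\label{foliation}
There is $r>0$ such that, for every smooth $\ph$ with small $C^{2,\alpha}$ norm, there is a foliation by graphs $\Gamma^\ph_t$, $|t|\le r$, on which $H+\partial_\nu\ph$ is a constant $h_\ph(t)$. Let $\rho_\ph>0$ be its normal speed. We omit $\ph$ from the notation when it is zero. Then $\Gamma_0=\widehat S$, and the following hold.
\begin{itemize}
\item[(a)] Every minimal graph with small $C^{2,\alpha}$ norm is a leaf $\Gamma_t$. If $h(t)=0$, then $\Gamma_t=\widehat S_t$ for a minimal surface $S_t$, and $\lambda(S_t)$ and $h'(t)$ have the same sign and comparable size.
\item[(b)] $\Gamma_t^\ph$ is within $C\|\ph\|_{C^{1,\alpha}}$ of $\Gamma_t$ in $C^{2,\alpha}$, and $\|\rho_\ph-\rho\|_{C^1}\le C\|\ph\|_{C^{2,\alpha}}$.
\item[(c)] With all integrals taken over $\Gamma^\ph_t$,
\[
h_\ph'(t)\int\rho=h'(t)\int\rho_\ph+\int\rho\,\rho_\ph\,\Delta_M\ph+O(\|\ph\|_{C^{1,\alpha}}).
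\]
\item[(d)] Suppose that a closed connected $g_\ph$-minimal surface lies between $\Gamma^\ph_{t_1}$ and $\Gamma^\ph_{t_2}$, and that $h_\ph'>0$ on $[t_1,t_2]$. Then it is a leaf, and it is strictly stable for $g_\ph$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho_0>0$ be the first eigenfunction of $L$ on $\widehat S$. We solve the system $H+\partial_\nu\ph=h$, $\int f\rho_0=t$ for the graph function $f$ and the constant $h$.

For $\ph=0$ the linearization is $(v,h)\mapsto(Lv-h,\int v\rho_0)$. It is an isomorphism because $\lambda(S)\ge0$. The term $\partial_\nu\ph$ defines a map $C^{2,\alpha}\to C^\alpha$ of size $O(\|\ph\|_{C^{1,\alpha}})$, whose derivative is $O(\|\ph\|_{C^{2,\alpha}})$. The implicit function theorem gives existence, uniqueness and (b). At $t=0$ and $\ph=0$, the function $\partial_tf$ is a positive multiple of $\rho_0$ if $\lambda(S)=0$, and of $L^{-1}1>0$ otherwise. So the graphs foliate.

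If $S$ is one-sided, uniqueness shows that the deck transformation maps $\Gamma_t$ to $\Gamma_{-t}$. Hence leaves project to embedded surfaces. Testing $L_{\Gamma_t}\rho=h'(t)$ with the first eigenfunction of $\Gamma_t$ completes (a).

On $\Gamma^\ph_t$ we have
\[
h_\ph'=L_{\Gamma^\ph_t}\rho_\ph+\nabla^2\ph(\nu,\nu)\rho_\ph-\nabla\ph\cdot\nabla^\Gamma\rho_\ph,\qquad
\nabla^2\ph(\nu,\nu)=\Delta_M\ph-\Delta_\Gamma\ph-H\partial_\nu\ph .
\]
Multiply the first identity by $\rho$ and integrate by parts. By (b), $L_{\Gamma_t^\ph}\rho=h'(t)+O(\|\ph\|_{C^{1,\alpha}})$, and (c) follows.

For (d), let $t_-\le t_+$ label the extreme leaves that touch the surface. The maximum principle gives $h_\ph(t_+)\le0\le h_\ph(t_-)$, so $t_-=t_+$. Since $h_\ph'>0$, the normal speed is a positive strict supersolution of the Jacobi equation of $g_\ph$.
\end{proof}

\subsection{The height estimate -- Proof of Proposition \ref{neck}}

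\begin{proof}[Proof of Proposition \ref{neck}]
Embed $M$ isometrically in a Euclidean space. By the Michael--Simon inequality \cite{MS}, there is $a_1>0$ such that $\|\zeta\|_{L^2}\le C\|\nabla\zeta\|_{L^1}$ whenever $|\{\zeta\neq0\}|\le a_1$. Split the range of $f$ into $\lceil a/a_1\rceil$ equal intervals, of length $d$. The interior $J_0$ of one of them has $|f^{-1}(J_0)|\le a_1$.

For $0\le i\le k$, let $J_i$ be the concentric interval of length $d(1-\frac i{2k})$. Put
\[
s_i=|f^{-1}(J_i)|,\qquad D_i=\int_{f^{-1}(J_i\setminus J_{i+1})}|\nabla f|^2,\qquad D=\int_\Sigma|\nabla f|^2 .
\]
Take for $\zeta$ the piecewise linear function of $f$ that equals one on $J_{i+1}$ and vanishes outside $J_i$. We obtain $s_{i+1}\le Ck^2d^{-2}D_is_i$. Since $\sum D_i\le D$, the inequality of arithmetic and geometric means gives
\[
s_k\le a_1\big(CkD/d^2\big)^k .
\]
As $\Sigma$ is connected, $f$ attains the midpoint of $J_0$. So $f^{-1}(J_k)$ contains an intrinsic ball of radius $cd$, and $s_k\ge cw^2$. Choose $k=\lceil3\log(1/w)\rceil$. If $CkD/d^2\le1/e$, then $cw^2\le a_1w^3$, which is false for small $w$. Hence $D\ge cw^2/k$.
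\end{proof}

We now regard $t$ as the smooth function whose level sets are the leaves $\Gamma_t$.

\begin{lemma}[\textbf{Height estimate}]\label{height}
Let $S$ be neutral, let $b_j\to0$, and let $\ph_j$ be $b_j$-small. Let $\Sigma_j$ be $g_{\ph_j}$-minimal surfaces of area at most $2\Lambda$ that converge to $S$ in Hausdorff distance. Let $\Sigma_j'$ be a lift, and let $w_j$ be the length of the interval $t(\Sigma_j')$. Then this interval contains a point $t_j$ such that
\[
|h(t_j)|\le b_j^{13/2},\qquad w_j\le o(b_j^6)+e^{-c/m_j},\qquad\text{where }m_j:=\max\{-h'(t_j),0\}.
\]
\end{lemma}

\begin{proof}
We drop $j$, call the point $t_*$, and put $F=b^{13/2}$. Write $t(\Sigma')=[t_-,t_+]$. We may assume $w>0$. The maximum principle gives $h(t_+)\le F$ and $h(t_-)\ge-F$, so $|h(t_*)|\le F$ for some $t_*\in[t_-,t_+]$. On this interval $h'\ge-m-Cw$. Therefore
\[
-(t-t_*)h(t)\le Fw+(m+Cw)w^2 .
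\]

Let $Y=\rho\nu$. In coordinates that follow the flow of $Y$, the metric is $\rho^2dt^2+\gamma_t$, so $\frac12\mathcal L_Yg$ has no mixed terms. Taking its trace on the tangent planes of $\Sigma'$ gives
\[
\operatorname{div}_{\Sigma'}Y=\rho h(t)+O(|\nabla^{\Sigma'}t|^2),\qquad Y\cdot\nabla^{\Sigma'}t=\rho^2|\nabla^{\Sigma'}t|^2 .
\]
Insert $X=(t-t_*)Y$ in the first variation formula $\int_{\Sigma'}e^\ph(\operatorname{div}_{\Sigma'}X+X\cdot\nabla\ph)=0$. We find
\[
\int_{\Sigma'}e^\ph\big(\rho^2+O(w)\big)|\nabla^{\Sigma'}t|^2=-\int_{\Sigma'}e^\ph(t-t_*)\rho\,\big(h(t)+\partial_\nu\ph\big)\le Cw\,(F+mw+w^2).
\]
By Proposition \ref{neck}, $w/\log(1/w)\le C(F+mw+w^2)$. Since $w\to0$, the term $w^2$ can be absorbed. Thus either $w\le CF\log(1/F)=o(b^6)$ or $m\ge c/\log(1/w)$.
\end{proof}

\subsection{Slightly unstable surfaces}

For a minimal surface $S$ put $\ell(S):=-\lambda(S)$. For a small constant $\ell_0$, let
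\[
\U:=\{S\text{ minimal for }g:\ |\widehat S|\le5\Lambda,\ 0<\ell(S)<\ell_0\}.
\]
This set may be infinite. For $S\in\U$, define its \emph{core} and its \emph{zone} by
\[
Z(S):=\{\operatorname{dist}(\cdot,S)\le\ell(S)^2\},\qquad Z^+(S):=\{\operatorname{dist}(\cdot,S)\le2\ell(S)^2\}.
\]
Choose a smooth function $\psi_S:M\to[0,1]$ that equals one on $Z(S)$, is supported in $Z^+(S)$, and satisfies $|\nabla^k\psi_S|\le C_k\ell(S)^{-2k}$.

\begin{lemma}\label{overlap}
There is $N_0$ such that, for all small $\ell_0$, every point of $M$ lies in at most $N_0$ zones. For each $\ell>0$, only finitely many $S\in\U$ have $\ell(S)\ge\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{compact}(a), a sequence $S_j\in\U$ with $\ell(S_j)\to0$ subconverges graphically to a neutral surface. The neutral surfaces with $|\widehat S|\le5\Lambda$ form a compact set. Hence there are finitely many foliations as in Lemma \ref{foliation} such that, for small $\ell_0$, every $S\in\U$ is a leaf $t_S$ of one of them, with $|t_S|\le r/2$.

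In that foliation $h(t_S)=0$ and $|h'(t_S)|\ge c\,\ell(S)$. As $h''$ is bounded, all other zeros of $h$ are at distance at least $c\,\ell(S)$ from $t_S$. This gives the finiteness. Each point of $Z^+(S)$ has a preimage with $|t-t_S|\le C\ell(S)^2$, and for small $\ell_0$ these intervals are pairwise disjoint. So each foliation contributes at most two zones through a given point.
\end{proof}

\begin{lemma}[\textbf{Dichotomy}]\label{dichotomy}
Given $I$ and $\eta>0$, the following holds if $\ell_0$ is small enough. Let $S\in\U$, let $b^2\le\ell(S)$, and let $\ph$ be $b$-small. If $\Sigma$ is a $g_\ph$-minimal surface with $|\Sigma|\le2\Lambda$ and $\ind(\widehat\Sigma)\le I$, then
\[
\text{either}\quad\Sigma\subset Z(S)\qquad\text{or}\quad|\Sigma\cap Z^+(S)|\le\eta .
\]
\end{lemma}

\begin{proof}
Suppose that both alternatives fail along a sequence with $\ell_j:=\ell(S_j)\to0$. By Lemma \ref{compact}, we may assume that $S_j$ converges to a neutral surface $S$ and that $\Sigma_j$ converges to a minimal surface. The latter meets $S$ in a set of positive area, so it equals $S$.

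We use the foliation of $S$ and drop $j$. Choose a lift $\Sigma'$ and a leaf $t'$ representing $S_j$, such that $t(\Sigma')$ contains a point within $C\ell^2$ of $t'$. Let $t_*,w,m$ be as in Lemma \ref{height}. Then $|t_*-t'|\le w+C\ell^2$, so $m\le C(\ell+w)$. Since $b^6\le\ell^3$, we get
\[
w\le o(\ell^3)+e^{-c/(\ell+w)} .
\]
As $w\to0$, this excludes $w\ge\ell$, and then gives $w=o(\ell^3)$. Hence $|t_*-t'|\le C\ell^2$, and $h'\le-c\ell$ between these two points. It follows that $|t_*-t'|\le Cb^{13/2}/\ell\le C\ell^{9/4}$. So $\Sigma_j$ lies within $o(\ell^2)$ of $S_j$, and therefore in $Z(S_j)$. This is a contradiction.
\end{proof}

We now fix the constants. Take an integer $N\ge32\Lambda N_0/a_0$. Then choose $\ell_0$ so that Lemma \ref{overlap} holds and Lemma \ref{dichotomy} holds with
\[
I=p+2N+1,\qquad\eta=a_0^2/(64\Lambda).
\]

\section{Existence of min-max solutions and convergence}\label{existence}

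\subsection{Solutions with a gap}

\begin{definition}\label{gap}
Let $0<b^2<\ell\le\ell_0$. An \emph{$(\ell,b)$-solution} is a sequence of critical points $u_i$ of $G_{A_b}$, with parameters $\ep_i\to0$ and $\ind\le p\le\ind+\nul$, such that:
\begin{itemize}
\item[(i)] the associated measures converge to the area measure $\mu$ of a $g_\ph$-minimal cycle $V$, where $\ph=DA_b(\mu)$, and $|\mu(M)-\omega_p|\le b$;
\item[(ii)] no component of $V$ lies in the core of a surface $S\in\U$ with $b^2\le\ell(S)<\ell$.
\end{itemize}
\end{definition}

\begin{proposition}[\textbf{Existence with a gap}]\label{exist}
There is $\ell\in(0,\ell_0]$ such that $(\ell,b)$-solutions exist for arbitrarily small $b$.
\end{proposition}

\begin{proof}
Suppose not. Then we can choose inductively $b_0>b_1>\dots>b_N>0$, with $b_0$ as small as we wish, such that there is no $(\ell_r,b_r)$-solution for any $r$. Here $\ell_0$ is the constant fixed above and $\ell_r:=b_{r-1}^2$ for $r\ge1$. The \emph{bands}
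\[
\mathcal B_r:=\{S\in\U:\ b_r^2\le\ell(S)<\ell_r\},\qquad0\le r\le N,
\]
are finite and pairwise disjoint.

\medskip
\textbf{Step 1.} A correction that selects the first empty band.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,a_0/8]$ and to $1$ on $[a_0/4,\infty)$. Put
\[
\chi_S(\mu):=\chi\Big(\int\psi_S\,d\mu\Big),\qquad e_r:=\prod_{S\in\mathcal B_r}(1-\chi_S),\qquad\Xi_r:=e_r\prod_{i<r}(1-e_i).
\]
Call $S$ \emph{active} at $\mu$ if $\int\psi_S\,d\mu\ge a_0/8$. If $S$ is not active, then $\chi_S$ vanishes near $\mu$. By Lemma \ref{overlap}, at most $N$ surfaces are active at any $\mu\in\mathcal M$.

Let $\zeta:\mathbb R\to[-1,1]$ be smooth, with $0\le\zeta'\le1$, with $\zeta'$ compactly supported, and with $\zeta(x)=x$ for $|x|\le1/2$. For $\theta\in[-1,1]$ define
\[
\Psi_\theta:=\sum_{r=0}^N\Xi_r\,b_r^{11}\Big(\theta+\zeta\big(b_r^{-11}A_{b_r}\big)\Big).
\]
Then $\Psi_{-1}\le0\le\Psi_1$. Since $\Xi_r$ involves only the bands $\mathcal B_0,\dots,\mathcal B_r$, we have
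\begin{equation}\label{DPsi}
D\Psi_\theta(\mu)=\sum_r\beta_r\,DA_{b_r}(\mu)+\sum_{S\text{ active}}\gamma_S\psi_S,\qquad\beta_r\in[0,1],\quad|\gamma_S|\le Cb_r^{11}\ \text{ for }S\in\mathcal B_r .
\end{equation}
For $S\in\mathcal B_r$ we have $|\nabla^k(\gamma_S\psi_S)|\le Cb_r^{11-4k}$ for $k\le3$. So \eqref{interp} holds for this summand, with $b=b_r$.

By \eqref{crude}, $\Psi_\theta$ and its first two derivatives are $O(b_0)$ on $\mathcal M$. For the term containing $\zeta''$ we use the last bound in \eqref{crude}, since $|A_{b_r}|\le Cb_r^{11}$ wherever this term is nonzero. Thus $\Psi_\theta$ is admissible.

Finally, consider the measures that annihilate $\psi_S$ for all active $S$ and $DA_{b_r}(\mu)$ for all $r$. They form a subspace of codimension at most $2N+1$, on which $D^2\Psi_\theta(\mu)=\sum_r\beta_rD^2A_{b_r}\le0$.

\medskip
\textbf{Step 2.} A critical point at the original level.

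By Lemma \ref{G}(b), the function $\theta\mapsto c_p(G_{\Psi_\theta})$ is continuous, and
\[
c_p(G_{\Psi_{-1}})\le c_p(E_\ep)\le c_p(G_{\Psi_1}).
\]
Choose $\theta_\ep$ with $c_p(G_{\Psi_{\theta_\ep}})=c_p(E_\ep)$. Let $u_\ep$ be the critical point given by Lemma \ref{G}(d), with associated $\ph_\ep$ and $\mu_\ep$. By \eqref{frozen}, its index as a critical point of $E_\ep(\,\cdot\,;g_{\ph_\ep})$ is at most $I$.

Along a sequence $\ep\to0$ we have $\theta_\ep\to\theta$ and $\mu_\ep\rightharpoonup\mu$. Hence $\ph_\ep\to\ph=D\Psi_\theta(\mu)$ smoothly. By Theorem \ref{AC}, $\mu$ is the area measure of a $g_\ph$-minimal cycle $V$. Each component $\Sigma$ has $\ind(\widehat\Sigma)\le I$, since the one-sided components are neutral. By \eqref{dey} and \eqref{defG},
\begin{equation}\label{mass}
\omega_p=\mu(M)-\int\ph\,d\mu+\Psi_\theta(\mu).
\end{equation}
In particular $\mu(M)\le\Lambda$. Lemma \ref{ratios} now applies, so \eqref{interp} holds for every summand of \eqref{DPsi}, with its own parameter $b_r$. The $g$-area of $V$ is at most $2\Lambda$. Therefore $V$ has at most $2\Lambda/a_0$ components, counted with multiplicity.

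\medskip
\textbf{Step 3.} The cutoffs are locally constant at $\mu$.

Suppose that $e_i$ vanishes near $\mu$ for all $i<r$; for $r=0$ this is no condition. Near $\mu$, the function $\Psi_\theta$ then involves only the indices $r,\dots,N$. The same is true of \eqref{DPsi}, so $\ph$ is $b_r$-small.

Let $S\in\mathcal B_r$, and apply Lemma \ref{dichotomy} to each component of $V$. If some component lies in $Z(S)$, then $\int\psi_S\,d\mu\ge a_0/2$, and $\chi_S=1$ near $\mu$. Otherwise
\[
\int\psi_S\,d\mu\le2\cdot\frac{2\Lambda}{a_0}\cdot\eta=\frac{a_0}{16},
\]
and $\chi_S=0$ near $\mu$. There are thus two cases. Either $\mathcal B_r$ contains an active surface and $e_r=0$ near $\mu$, or no component of $V$ lies in a core of $\mathcal B_r$ and $e_r=1$ near $\mu$. In the first case we pass to $r+1$. As there are $N+1$ bands and at most $N$ active surfaces, the second case occurs for some $r\le N$.

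\medskip
\textbf{Step 4.} Conclusion.

For this $r$, we have $\Xi_r=1$ near $\mu$, and all other $\Xi_i$ vanish there. By \eqref{fbounds}, $|A_{b_r}(\mu)|\le Cb_r^{12}$, so the truncation $\zeta$ has no effect. Hence
\[
\Psi_{\theta'}=A_{b_r}+\theta'b_r^{11}\quad\text{in a weak neighborhood of $\mu$, for every }\theta'.
\]
For small $\ep$, the functionals $G_{\Psi_{\theta_\ep}}$ and $G_{A_{b_r}}$ therefore differ by a constant near $u_\ep$. Also $\ph=DA_{b_r}(\mu)$, and \eqref{mass} gives $|\mu(M)-\omega_p|\le Cb_r^{11}\le b_r$. We have produced an $(\ell_r,b_r)$-solution, which is a contradiction.
\end{proof}

From now on we fix $\ell$ as in Proposition \ref{exist}, a sequence $b_j\to0$, and $(\ell,b_j)$-solutions with limits $V_j,\mu_j,\ph_j$. By Lemma \ref{ratios} and \eqref{interp}, $\mu_j$ has uniformly bounded area ratios and $\ph_j$ is $b_j$-small. By \eqref{frozen} and \eqref{crude}, the Allen--Cahn solutions involved have index at most $p$.

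\subsection{Absence of necks and of multiplicity}

\begin{proposition}\label{noneck}
Let $\Sigma_j$ be a component of $V_j$. Suppose that $\Sigma_j\to S$ as in Lemma \ref{compact}, with $\lambda(S)\ge0$. Then, for large $j$, $\widehat\Sigma_j$ is a leaf of the foliation $\Gamma^{\ph_j}_t$ of $S$, and it is strictly stable for $g_{\ph_j}$.
\end{proposition}

\begin{proof}
If $\lambda(S)>0$, then $h'>0$ near zero, and the claim follows from Lemma \ref{foliation}(c) and (d). So let $S$ be neutral. We drop $j$, choose a lift $\Sigma'$, and take $t_*,w,m$ from Lemma \ref{height}. Note that $m\to0$, because $t_*\to0$ and $h'(0)=0$.

\medskip
\textbf{Step 1.} We have $m\le b^{3/2}$ for large $j$.

Suppose instead that $m>b^{3/2}$ along a subsequence. Then $|h(t_*)|/m\le b^{13/2}/m=o(m^2)$. Since $h''$ is bounded, $h$ has a zero $t'$ with $|t'-t_*|=o(m^2)$ and $h'(t')=-(1+o(1))m$. The corresponding minimal surface $S'$ has $|\widehat S'|\le5\Lambda$, and $\ell(S')$ is comparable to $m$. Hence $S'\in\U$ and $b^2\le\ell(S')<\ell$.

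By Lemma \ref{height}, $w=o(m^2)$. So $\Sigma$ lies within $o(m^2)$ of $S'$, and therefore in $Z(S')$. This contradicts Definition \ref{gap}(ii).

\medskip
\textbf{Step 2.} The attraction makes the nearby leaves stable.

By Step 1 and Lemma \ref{height}, $w=o(\delta)$, where $\delta=b^6$. By Lemma \ref{foliation}(b), $\Sigma'$ lies between $\Gamma^\ph_{t_*-\delta}$ and $\Gamma^\ph_{t_*+\delta}$. Let $|t-t_*|\le\delta$. Then $h'(t)\ge-2b^{3/2}$. From \eqref{attr} and \eqref{heat},
\[
\Delta_M\ph=\kappa P_{\delta^2}\mu-\kappa P_{b^{10}}\mu\ \ge\ \kappa P_{\delta^2}\mu-Cb^2 .
\]
For $y\in\Sigma$, monotonicity gives $\mu(B_\delta(y))\ge c\delta^2$. By the lower bound for the heat kernel, $\kappa P_{\delta^2}\mu\ge c\kappa/\delta=cb$ at every point within distance $C\delta$ of $\Sigma$.

The convergence of $\Sigma'$ is graphical outside a finite set, so its projection covers all but $o(1)$ of the area of $\widehat S$. Consequently at least half of $\Gamma^\ph_t$ is within $C\delta$ of $\Sigma'$. Lemma \ref{foliation}(c) now yields
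\[
h_\ph'(t)\ge cb-Cb^{3/2}>0\qquad\text{for }|t-t_*|\le\delta .
\]
We conclude by Lemma \ref{foliation}(d).
\end{proof}

\begin{corollary}\label{multone}
For large $j$, the cycle $V_j$ is two-sided and has multiplicity one.
\end{corollary}

\begin{proof}
Otherwise, by Theorem \ref{AC}(b), infinitely many $V_j$ have a component $\Sigma_j$ that is neutral for $g_{\ph_j}$. By Lemma \ref{compact}(a), a subsequence converges graphically to a neutral surface of $g$. Proposition \ref{noneck} then says that $\Sigma_j$ is strictly stable, which is a contradiction.
\end{proof}

\subsection{The second variation of the attraction}

The functional $G_{A_b}$ has more nonpositive directions than the Allen--Cahn energy of the metric $g_\ph$. We show that they all come from Jacobi eigenvalues of size $O(b)$.

\begin{proposition}\label{eigen}
For large $j$ we have $\lambda_p(V_j;g_{\ph_j})\le Cb_j$ and $\lambda_{p+1}(V_j;g_{\ph_j})\ge0$.
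\end{proposition}

\begin{proof}
The second inequality follows from the index bound and Theorem \ref{AC}(c). For the first, fix $j$ and write $b=b_j$, $\Sigma=V_j$ and $G=G_{A_b}$. Let $u$ be a term of the $(\ell,b)$-solution, with parameter $\ep$. Below, $o(1)$ refers to $\ep\to0$ with $j$ fixed, while the constants $C$ do not depend on $j$.

\medskip
\textbf{Step 1.} The variation of the metric.

Given $v\in H^1(M)$, put $\psi:=\dot\ph$ and $f:=-\kappa K_b^{1/2}\dot\mu$. Then $\psi=K_b^{1/2}f$. We write $\|f\|$ for the norm in $L^2(M,g)$. Since $D^2A_b(\dot\mu,\dot\mu)=-\|f\|^2/\kappa$, the two expressions in \eqref{hess} show that $\E_{u\ph}(v,\psi)+\E_{\ph\ph}(\psi,\psi)+\|f\|^2/\kappa=0$. Adding this to the first expression gives
\begin{equation}\label{lower}
G''(v,v)\ge\E_{uu}(v,v)+2\E_{u\ph}(v,\psi)+\|f\|^2/\kappa .
\end{equation}

By the spectral theorem, $\psi=P_{\delta^2/2}\widetilde f$ with $\|\widetilde f\|_{H^1}^2\le2\|f\|^2$. Indeed, $\widetilde f=K^{1/2}f$ for $K=\int_0^{b^{10}-b^{12}}P_t\,dt$. For $t\le1$ we have $(P_t\widetilde f)^2\le P_t(\widetilde f^{\,2})$ and $|\nabla P_t\widetilde f|^2\le CP_t(|\nabla\widetilde f|^2)$. Hence, by \eqref{heat},
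\begin{equation}\label{trace}
\int_\Sigma\big(\psi^2+|\nabla\psi|^2\big)\le C\,\|P_{\delta^2/2}\mu_j\|_\infty\|f\|^2\le Cb\,\|f\|^2/\kappa .
\end{equation}
Also $\|\psi\|_{C^2}\le C_b\|f\|$, with $C_b$ independent of $\ep$.

\medskip
\textbf{Step 2.} The variation of the profile.

From here on we compute in the metric for which $u$ solves the Allen--Cahn equation. Put $\mathcal L:=-\ep\Delta+\ep^{-1}W''(u)$ and $Q(v,v'):=\int v\mathcal Lv'=\sigma\E_{uu}(v,v')$. Integrating by parts and using the equation,
\begin{equation}\label{mixed}
\sigma\E_{u\ph}(v,\psi)=\int\psi\Big(\frac\ep2\nabla u\cdot\nabla v+\frac{3}{2\ep}W'(u)v\Big)=\int v\Big(\frac{\psi W'(u)}\ep-\frac\ep2\nabla\psi\cdot\nabla u\Big).
\end{equation}
The first term on the right reflects the change in the width of the transition layer. We remove it by a change of variable.

Let $q(s)=\tanh(s/\sqrt2)$ and $Y(s)=sq'(s)$, so that $-Y''+W''(q)Y=-2W'(q)$. Let $d$ be the signed distance to $\{u=0\}$. Let $y$ be $Y(d/\ep)$ multiplied by a fixed cutoff function of $d$. By Theorem \ref{AC}(c), $u=q(d/\ep)+O(\ep^2)$, and $\Delta d=o(1)+O(|d|)$ near $\Sigma$. Therefore
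\[
\mathcal Ly=-\frac2\ep W'(u)+R_1,\qquad R_1=-Y'(d/\ep)\Delta d+O(\ep),\qquad\int R_1^2=o(\ep).
\]
Set $z:=-\psi y/2$. Then \eqref{mixed} equals $Q(v,z)+\int Rv$, where
\[
R=-\frac\ep2\nabla\psi\cdot\nabla u-\ep\nabla\psi\cdot\nabla y-\frac\ep2y\Delta\psi+\frac12\psi R_1 .
\]
The measures $\ep|\nabla u|^2$, $\ep|\nabla y|^2$, $\ep^{-1}y^2$ and $\ep^{-1}|yW'(u)|$ converge to universal multiples of the area measure of $\Sigma$. Using \eqref{trace}, we obtain a constant $C_1$, independent of $j$, such that for small $\ep$
\begin{equation}\label{errors}
|Q(z,z)|+2\Big|\int Rz\Big|\le C_1b\,\frac{\|f\|^2}\kappa,\qquad\frac1\ep\int R^2\le C_1b\,\frac{\|f\|^2}\kappa .
\end{equation}
Here we also used that $\ep\int z^2=o(1)\|f\|^2$.

\medskip
\textbf{Step 3.} Conclusion.

Let $\bar v:=v+z$, which depends linearly on $v$. By \eqref{lower},
\[
\sigma G''(v,v)\ge Q(\bar v,\bar v)-Q(z,z)+2\int R\bar v-2\int Rz+\sigma\|f\|^2/\kappa .
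\]
Put $B:=4C_1b/\sigma$. We use \eqref{errors} and the inequality $2|\int R\bar v|\le B\ep\int\bar v^2+(B\ep)^{-1}\int R^2$. When $C_1b\le\sigma/4$, this gives
\[
\sigma G''(v,v)\ge Q(\bar v,\bar v)-B\ep\int\bar v^2+\frac{\sigma}{2\kappa}\|f\|^2 .
\]
There is a $p$-dimensional space on which $G''\le0$. On it the map $v\mapsto\bar v$ is injective, because $\bar v=0$ forces $f=0$, hence $z=0$ and $v=0$. On the image, $Q(\bar v,\bar v)\le B\ep\int\bar v^2$. So the $p$-th eigenvalue of $-\Delta+\ep^{-2}W''(u)$ is at most $B$. Letting $\ep\to0$ and using Theorem \ref{AC}(c), we get $\lambda_p(\Sigma;g_{\ph_j})\le B$.
\end{proof}

\subsection{The Morse index theorem -- Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{multone}, $V_j$ is a disjoint union of at most $2\Lambda/a_0$ two-sided surfaces, each of index at most $p$. Pass to a subsequence along which their number is constant and each of them converges as in Lemma \ref{compact}.

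Let $\Sigma_j\to S$ be one of these sequences. We claim that $\Sigma_j$ is eventually a graph over $\widehat S$ that tends to zero in $C^2$. If the multiplicity is one, this is Lemma \ref{compact}(a). Otherwise $\lambda(S)\ge0$, and it follows from Proposition \ref{noneck}.

Let $S_1,\dots,S_n$ be the distinct limits, and let $k_i$ be the number of components that converge to $S_i$. Limits of disjoint surfaces cannot cross, so the $S_i$ are disjoint by the maximum principle. If $k_i\ge2$ or $S_i$ is one-sided, there are two disjoint $g_{\ph_j}$-minimal graphs over $\widehat S_i$. By the Harnack inequality, their normalized difference subconverges to a positive Jacobi field. So $S_i$ is neutral in these cases.

Let $\widehat\Sigma$ be the disjoint union of $k_i$ copies of each $\widehat S_i$. By Definition \ref{gap}(i), $|\widehat\Sigma|=\omega_p$. Both the surfaces and the metrics converge in $C^2$, so the Jacobi eigenvalues of $V_j$ converge to those of $\widehat\Sigma$. Proposition \ref{eigen} then gives
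\[
\lambda_p(\widehat\Sigma)\le0\le\lambda_{p+1}(\widehat\Sigma),
\]
which are the two inequalities in \eqref{maineq}.
\end{proof}

\subsection{Embedded surfaces of large index -- Proof of Corollary \ref{cor}}

\begin{proof}[Proof of Corollary \ref{cor}]
In this proof the constants depend only on $(M,g)$. Let $\Sigma_p$ be the union of the surfaces $S_i$ of Theorem \ref{main} that are not neutral. It is two-sided and embedded, with $|\Sigma_p|\le\omega_p$ and $\ind(\Sigma_p)\le p$. The neutral surfaces contribute at most $\sum k_i\le\omega_p/a_0\le Cp^{1/3}$ to the last sum in \eqref{maineq}. Hence $\ind(\Sigma_p)+\nul(\Sigma_p)\ge p-Cp^{1/3}$.

Ejiri and Micallef \cite[Theorem 4.3]{EM} proved that a closed oriented minimal immersion of genus $\gamma$ in $M$ satisfies $\ind+\nul\le C\cdot\text{area}+6\gamma$. We apply this to each component of $\Sigma_p$, or to its orientation cover, and sum. The result is
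\[
p-Cp^{1/3}\le C|\Sigma_p|+6\,b_1(\Sigma_p;\mathbb Z_2).
\]
Since $|\Sigma_p|\le Cp^{1/3}$, the bound on $b_1$ follows for large $p$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aiex} N. S. Aiex, Non-compactness of the space of minimal hypersurfaces, Math. Ann. 370 (2018).
\bibitem{BBN} H. Bray, S. Brendle, A. Neves, Rigidity of area-minimizing two-spheres in three-manifolds, Comm. Anal. Geom. 18 (2010).
\bibitem{Can} R. Caniato, Topology, Morse index, and area of minimal surfaces in three-manifolds, arXiv:2609.32001.
\bibitem{CFS} M. Caselli, E. Florit-Simon, J. Serra, Yau's conjecture for nonlocal minimal surfaces, arXiv preprint (2023).
\bibitem{CDSV} H. Chan, S. Dipierro, J. Serra, E. Valdinoci, Nonlocal approximation of minimal surfaces: optimal estimates from stability, arXiv:2308.06328.
\bibitem{CKM} O. Chodosh, D. Ketover, D. Maximo, Minimal hypersurfaces with bounded index, Invent. Math. 209 (2017).
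\bibitem{CM} O. Chodosh, C. Mantoulidis, Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates, Ann. of Math. 191 (2020).
\bibitem{CS} A. C.-P. Chu, D. Stern, Minimal surface doublings and electrostatics for Schr\"odinger operators, arXiv preprint (2025).
\bibitem{Dey} A. Dey, A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory, Geom. Funct. Anal. 32 (2022).
\bibitem{EM} N. Ejiri, M. Micallef, Comparison between second variation of area and second variation of energy of a minimal surface, Adv. Calc. Var. 1 (2008).
\bibitem{Gas} P. Gaspar, The second inner variation of energy and the Morse index of limit interfaces, J. Geom. Anal. 30 (2020).
\bibitem{GG} P. Gaspar, M. Guaraco, The Allen--Cahn equation on closed manifolds, Calc. Var. Partial Differential Equations 57 (2018).
\bibitem{Gho} N. Ghoussoub, Duality and perturbation methods in critical point theory, Cambridge University Press, 1993.
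\bibitem{Gua} M. Guaraco, Min-max for phase transitions and the existence of embedded minimal hypersurfaces, J. Differential Geom. 108 (2018).
\bibitem{HT} J. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, Calc. Var. Partial Differential Equations 10 (2000).
\bibitem{KMN} D. Ketover, F. C. Marques, A. Neves, The catenoid estimate and its geometric applications, J. Differential Geom. 115 (2020).
\bibitem{LS} A. Lazer, S. Solimini, Nontrivial solutions of operator equations and Morse indices of critical points of min-max type, Nonlinear Anal. 12 (1988).
\bibitem{LMN} Y. Liokumovich, F. C. Marques, A. Neves, Weyl law for the volume spectrum, Ann. of Math. 187 (2018).
\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Sheeting property and rigidity for stable solutions to the Allen--Cahn equation, arXiv:2610.08499.
\bibitem{Man} C. Mantoulidis, Variational aspects of phase transitions with prescribed mean curvature, Calc. Var. Partial Differential Equations 61 (2022).
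\bibitem{MN1} F. C. Marques, A. Neves, Morse index and multiplicity of min-max minimal hypersurfaces, Camb. J. Math. 4 (2016).
\bibitem{MN2} F. C. Marques, A. Neves, Morse index of multiplicity one min-max minimal hypersurfaces and topology, Adv. Math. 378 (2021).
\bibitem{MZ} L. Mazurowski, X. Zhou, Infinitely many half-volume constant mean curvature hypersurfaces via min-max theory, arXiv preprint (2024).
\bibitem{MS} J. Michael, L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$, Comm. Pure Appl. Math. 26 (1973).
\bibitem{Sharp} B. Sharp, Compactness of minimal hypersurfaces with bounded index, J. Differential Geom. 106 (2017).
\bibitem{Song} A. Song, Existence of infinitely many minimal hypersurfaces in closed manifolds, Ann. of Math. 197 (2023).
\bibitem{SS} J. Stevens, A. Sun, Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions, arXiv:2112.02389.
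\bibitem{TW} Y. Tonegawa, N. Wickramasekera, Stable phase interfaces in the van der Waals--Cahn--Hilliard theory, J. Reine Angew. Math. 668 (2012).
\bibitem{WZ} Z. Wang, X. Zhou, Min-max minimal hypersurfaces with higher multiplicity, arXiv preprint (2022).
\bibitem{Zhou} X. Zhou, On the multiplicity one conjecture in min-max theory, Ann. of Math. 192 (2020).
\end{thebibliography}

\end{document}
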